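\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fD}{\mathfrak D}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bm}{\mathbf m}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{The optimal rate of Landau damping in Sobolev spaces for a weakly collisional Vlasov-Fokker-Planck equation}
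\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how fast Sobolev perturbations of the Maxwellian decay for the Vlasov-Poisson equation on $\T^n\times\R^n$ with nonlinear Fokker-Planck collisions of small frequency $\nu$. For perturbations of size $\nu^{1/3}$, the known bound on the $x$-dependent part is $e^{-\delta\nu^{1/3}t}$. We replace $\nu^{1/3}t$ by $\min\{\nu t^3,(\nu t^3\log\nu^{-1})^{1/2},t\}$, show that this exponent has the optimal order at every time, and find the sharp constant in each of its three regimes. The middle regime does not occur in the linearized theory. It is caused by fine velocity structure in the spatial average, which collisions erase only slowly. In particular, the Su-Oberman law $e^{-c\nu t^3}$ fails for the nonlinear equation, even below the stability threshold.
\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

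\section{Introduction}

We study a single-species plasma with a neutralizing background and nonlinear Fokker-Planck collisions. For $(x,v)\in\T^n\times\R^n$, with $\T=\R/2\pi\mathbb Z$, the model is
\begin{equation}\label{VFP}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu\varrho\big(\vartheta\Delta_vF+\nabla_v\cdot((v-u)F)\big),\\
&E=-\nabla_x(-\Delta_x)^{-1}(\varrho-1),\\
&\varrho=\int F\dd v,\qquad \varrho u=\int vF\dd v,\qquad \varrho|u|^2+n\varrho\vartheta=\int|v|^2F\dd v .
\end{aligned}\right.
\end{equation}
The collision frequency $\nu>0$ is small, and $F$ is close to $\mu=(2\pi)^{-n/2}e^{-|v|^2/2}$.

When $\nu=0$, the linear decay of $E$ found by Landau \cite{Landau} persists for analytic and Gevrey perturbations \cite{MV,BMM}, while plasma echoes obstruct the same theory in Sobolev spaces \cite{Becho}. Bedrossian \cite{B} showed that collisions suppress the echoes in \eqref{VFP} if the Sobolev norm of the perturbation is $\eps\le c_0\nu^{1/3}$. He proved that the $x$-dependent part of $F$ is then $O(\eps e^{-\delta\nu^{1/3}t})$.

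Later work has concentrated on the size of the data. Chaturvedi, Luk and Nguyen \cite{CLN} obtained the same threshold for Landau collisions. Bedrossian, Zhao and Zi \cite{BZZ} and Luo \cite{Luo24} allowed larger Gevrey data, and Zhao and Zi \cite{ZZlow} treated rough data of size $\nu^{1/2}$. The exponent $1/3$ is now known to be sharp for Landau collisions \cite{ZZ} and for linear Fokker-Planck collisions \cite{Luo26,ZZ}. To our knowledge, none of these works gives a rate that is uniform in $\nu$ and better than $e^{-\delta\nu^{1/3}t}$.

Linear theory suggests much faster decay. Phase-mixed modes are damped like $e^{-\nu t^3/3}$, as observed by Su and Oberman \cite{SO}. The Landau roots survive weak collisions and give a decay rate of order one \cite{LB,NBS}; see \cite{Tristani} for rigorous linear estimates. The question addressed here is how much of this holds for \eqref{VFP}.

We normalize $\dd x$ to have total mass one, and write $f_0=\int f\dd x$ and $f_{\neq}=f-f_0$. Throughout, we fix integers
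\[
N\ge50(n+9),\qquad q>\frac n2+4,\qquad m=N+q .
\]
We say that $F_{in}$ is \emph{admissible of size $\eps$} if $\norm{F_{in}-\mu}_{H^N_m}\le\eps$ and
\begin{equation}\label{norml}
\iint F_{in}=1,\qquad \iint vF_{in}=0,\qquad \iint|v|^2F_{in}+\norm{E(0)}_2^2=n .
\end{equation}
These three quantities are conserved by \eqref{VFP}. Set
\[
\Lambda=\log\frac1\nu,\qquad \Theta(t)=\min\Big\{\nu t^3,\ \sqrt{\nu t^3\Lambda},\ t\Big\}.
\]

\begin{theorem}\label{thm1}
There are $c_0,\nu_0,\delta>0$, depending only on $n,N,q$, with the following property. If $\nu\le\nu_0$ and $F_{in}$ is admissible of size $\eps\le c_0\nu^{1/3}\Lambda^2$, then \eqref{VFP} has a unique global solution, and
\begin{align*}
\norm{F_{\neq}(t)}_{L^2_q}&\lesssim\eps e^{-\delta\Theta(t)},\\
|\hat\varrho(t,k)|+|\hat u(t,k)|+|\hat\vartheta(t,k)|&\lesssim\eps\jap{k,kt}^{2-N}e^{-\delta\Theta(t)}\qquad(k\neq0),\\
|u_0(t)|+|\vartheta_0(t)-1|&\lesssim\eps^2\jap t^{4-2N}e^{-2\delta\Theta(t)},\\
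\norm{F_0(t)-\mu}_{H^{N-5}_q}&\lesssim\eps e^{-2\nu t}.
\end{align*}
The implicit constants do not depend on $\nu,\eps,t,k$.
\end{theorem}

The second theorem shows that $\Theta$ is optimal and identifies the constants. Consider the dispersion functions of the collisionless problem,
\[
D_k(\lambda)=1+\int_0^\infty e^{-\lambda s}se^{-|k|^2s^2/2}\dd s,\qquad k\in\mathbb Z^n\setminus\{0\}.
\]
It is classical that they have zeros, and that all zeros lie in $\operatorname{Re}\lambda<0$ \cite{Landau,Penrose}. Any right half-plane contains zeros for only finitely many pairs $(k,\lambda)$. Let $-\gamma_L<0$ be the largest real part of a zero, so that $\gamma_L$ is the Landau damping rate. Define
\[
\ell(t)=\log\frac1\eps+\frac{2N-3}4\log_+\frac1{\nu t},\qquad
\Phi(t)=\int_0^t\min\big\{2\sqrt{\nu s\,\ell(s)},\ \gamma_L\big\}\dd s .
\]
Let $\fD(t)$ be the supremum of $\norm{F_{\neq}(t)}_{L^2_q}$ over all admissible data of size $\eps$.

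\begin{theorem}\label{thm2}
Let $A\ge1$ and $\theta\in(0,1)$. There are $c_0,c_1,C_1,\nu_0>0$, depending only on $n,N,q,A,\theta$, such that the following hold for $\nu\le\nu_0$ and $\nu^A\le\eps\le c_0\nu^{1/3}\Lambda^2$.
\begin{itemize}
\item[(i)] If $\nu t^3\le\Lambda$, then $\fD(t)\approx\eps e^{-\nu t^3/3}$.
\item[(ii)] If $\nu t^3\ge C_1\Lambda$, then $\fD(t)\le e^{-(1-\theta)\Phi(t)}$.
\item[(iii)] If $\nu t^3\ge C_1\Lambda$ and $\nu\Lambda t\notin[c_1,C_1]$, then $\fD(t)\ge e^{-(1+\theta)\Phi(t)}$.
\item[(iv)] There is $C$, independent of $\nu,\eps,t$, such that $\fD(t)\gtrsim\eps e^{-C\Theta(t)}$ for all $t\ge0$.
\end{itemize}
Statements (ii) and (iii) also hold for the supremum of $\norm{E(t)}_2$.
\end{theorem}

In particular, if $\nu\to0$ and $\nu^A\le\eps=o(\nu^{1/3}\Lambda^2)$, then
\begin{equation}\label{law}
\log\frac\eps{\fD(t)}\sim
\begin{cases}
\frac13\nu t^3,&\nu^{-1/3}\ll t\le(\Lambda/\nu)^{1/3},\\[1mm]
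\frac43\sqrt{\nu t^3\ell(t)},&(\Lambda/\nu)^{1/3}\ll t\ll(\nu\Lambda)^{-1},\\[1mm]
\gamma_Lt,&t\gg(\nu\Lambda)^{-1}.
\end{cases}
\end{equation}

\begin{remark}
For large $N$, the hypotheses of \cite[Theorem 1]{B} imply ours, with $N=\sigma+1/2$ and $m=m'$ in the notation of that paper. Since $\delta\Theta(t)\ge\nu^{1/3}t-C$, Theorem \ref{thm1} implies all the conclusions of that theorem. Our proof does not use it. The extra factor $\Lambda^2$ in the size of the data is a by-product, and we do not study its optimality. For linear collisions, Luo \cite{Luo26} finds norm inflation at size $\nu^{1/3}\Lambda^{7/3}$.
\end{remark}

\begin{remark}
For the equation linearized at $\mu$, Lemmas \ref{lem:semi} and \ref{lem:lin} give $\norm{E(t)}_2\lesssim\eps e^{-c\min(\nu t^3,t)}$. By Theorem \ref{thm2}(iii), this bound fails for \eqref{VFP} throughout the middle range of \eqref{law}, for every polynomial size $\eps=\nu^A$. The data that show this are positive and real analytic. As in \cite{B}, no sign condition is imposed on admissible data in general.
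\end{remark}

\begin{remark}
In the two transition windows $t\approx(\Lambda/\nu)^{1/3}$ and $t\approx(\nu\Lambda)^{-1}$ we determine the exponent only up to constant factors. We expect (ii) to be sharp in the second window as well, but we do not prove this. The lower bounds concern the worst case at a given time, and the data depend on that time.
\end{remark}

Here is a heuristic for the middle regime. The spatial average $F_0-\mu$ is not mixed, so by time $t\ll\nu^{-1}$ its Fourier transform has only been multiplied by $e^{-\nu t|\eta|^2}$. Through the term $E\cdot\nabla_vF_0$, the frequencies $|\eta|\approx s$ feed the density at time $t-s$ back into the density at time $t$. For data in $H^N$ the gain can be as large as
\[
\eps s^{3/2-N}e^{-\nu ts^2}\approx e^{-\ell-\nu ts^2}.
\]
Repeating this step gives decay at the rate $(\ell+\nu ts^2)/s$, whose minimum over $s$ is $2\sqrt{\nu t\ell}$. This mechanism dominates until its rate reaches $\gamma_L$. In the collisionless setting it is well known that a rough or finely structured background slows Landau damping \cite{GS,LZ}.

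Several of our tools come from earlier work. The collisional Volterra equation and the exchange of derivatives for velocity weights are from \cite{B}. The use of Schur's test and of traces on lines in the density estimate is from \cite{BMM}. The vector field $\nabla_v+t\nabla_x$ was used for weak collisions in \cite{CLN}. Exact solutions with vanishing field, as in \S\ref{sec:early}, appear in \cite{Zil,Luo26}. The new ingredients are the time weights of \S\ref{sec:late} and the positivity argument of \S\ref{sec:dip}.

\subsection{Notation and conventions}

We write $\jap v=(1+|v|^2)^{1/2}$ and
\[
\hat f(k,\eta)=\iint e^{-ik\cdot x-i\eta\cdot v}f\dd v\dd x,\qquad
\norm f_{H^j_l}^2=\sum_{|\alpha|\le j}\norm{\jap v^l\partial_{x,v}^\alpha f}_2^2,\qquad L^2_l=H^0_l .
\]
On the Fourier side, $\partial^\beta$ means $\partial_\eta^\beta$. We write $f\lesssim g$ for $f\le Cg$ with $C$ independent of $\nu,\eps,t,k$, and $f\approx g$ if also $g\lesssim f$. The symbol $o(1)$ refers to $\nu\to0$, and $\nu$ is always small in terms of all fixed constants. Whenever two times $\tau\le t$ occur, $s$ denotes $t-\tau$.

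For a unit vector $\omega$ and $l>(n-1)/2$ we have the trace inequality
\begin{equation}\label{trace}
\int_\R|\hat f(r\omega)|^2\dd r\lesssim\norm f_{L^2_l(\R^n)}^2 .
\end{equation}
Finally, we fix
\[
T=\Lambda\nu^{-1/3},\qquad d=4(n+9),\qquad X=H^{n+5}_{q+1}.
\]
Note that $\jap k^{n+1}\jap\eta^4|\partial^\beta\hat f(k,\eta)|\lesssim\norm f_X$ for $|\beta|\le4$. Also $\Theta(t)\ge\nu^{1/3}t-1$ for all $t$, and $\Theta(t)\ge\Lambda\nu^{1/3}t$ for $t\ge T$.

\section{Outline of the proof}

Up to time $T$ we use energy estimates and a Volterra equation to control the echoes (\S\ref{sec:dens}--\S\ref{sec:dist}). After a time of order $(\Lambda/\nu)^{1/3}$, the function $F_{\neq}$ is smaller than a large power of $\nu$. From then on the moments solve a small perturbation of the linear problem around the evolving spatial average. We analyze that problem from above in \S\ref{sec:late} and from below in \S\ref{sec:lower}.

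\subsection{Reformulation of the problem}

Let $F=\mu+h$ and
\[
\rho=\int h\dd v,\qquad J=\int vh\dd v,\qquad M=\frac1n\int|v|^2h\dd v,\qquad p=\varrho\vartheta-1=M-\frac{|J|^2}{n\varrho}.
\]
With $L=\Delta_v+\nabla_v\cdot(v\,\cdot)$ and $\cA=-v\cdot\nabla_x+\nu L$, equation \eqref{VFP} becomes
\begin{equation}\label{heq}
\partial_th=\cA h+\cN,\qquad \cN=\nabla_v\cdot(-EF+\nu\cG),\qquad \cG=p\nabla_vF+\rho vF-JF .
\end{equation}
By \eqref{norml},
\begin{equation}\label{p0}
\rho_0=0,\qquad J_0=0,\qquad p_0=-\frac1n\int\Big(|E|^2+\frac{|J|^2}\varrho\Big)\dd x .
\end{equation}
Thus the coefficients $\bc=(E,\rho,J,p)$ are determined by $h_{\neq}$.

Put $a(s)=(1-e^{-\nu s})/\nu$ and $b(s)=(1-e^{-2\nu s})/2$. The method of characteristics gives
\begin{equation}\label{semi}
\widehat{e^{s\cA}f}(k,\eta)=e^{-Q}\hat f(k,\eta'),\qquad \eta'=e^{-\nu s}\eta+a(s)k,
\end{equation}
where
\[
Q=\nu\int_0^s|e^{-\nu r}\eta+a(r)k|^2\dd r=\nu\int_0^se^{2\nu r}|\eta'-a(r)k|^2\dd r .
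\]
For $k=0$ we have $Q=b(s)|\eta|^2$. For $\eta=0$ we write $e^{-Q}=S_k(s)$. Since $a$ is concave,
\begin{equation}\label{S}
S_k(s)\le\exp\big(-\tfrac13|k|^2\nu sa(s)^2\big).
\end{equation}
Recall that $s/2\le a(s)\le s$ for $s\le1/\nu$, and that $\nu sa(s)^2\ge s/(4\nu)$ for $s\ge1/\nu$.

\begin{lemma}\label{lem:semi}
We have $Q\ge c|k|^2\nu sa(s)^2$ and
\begin{gather}
|\partial^\beta\widehat{e^{s\cA}f}(k,\eta)|\lesssim_\beta e^{-(1-b(s))Q}\sum_{\beta'\le\beta}|(\partial^{\beta'}\hat f)(k,\eta')|,\label{semi1}\\
\norm{e^{s\cA}f_{\neq}}_{L^2_q}\lesssim e^{-c\nu sa(s)^2}\norm f_{L^2_q}.\label{semi2}
\end{gather}
\end{lemma}

\begin{proof}
The curve $\eta(r)=e^{-\nu r}\eta+a(r)k$ satisfies $k=\dot\eta+\nu\eta$. Testing against $r(s-r)$ and integrating by parts gives
\[
|k|s^3\lesssim s^{3/2}(1+\nu s)\norm\eta_{L^2(0,s)}.
\]
This is the first claim, because $a(s)\approx s/(1+\nu s)$.

The function $Q$ is quadratic in $\eta$, with Hessian $2b(s)I$, and $|\nabla_\eta Q|\le2\sqrt{b(s)Q}$ by Cauchy-Schwarz. This gives \eqref{semi1}. Since $b\le1/2$, \eqref{semi2} follows from Plancherel's identity. The Jacobian factor $e^{n\nu s/2}$ is absorbed by decreasing $c$.
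\end{proof}

For $f=f(v)$ let $[f]_j=\sum_{|\beta|\le3}\sup_\eta\jap\eta^j|\partial^\beta\hat f(\eta)|$. Treating $\nu s\le1$ and $\nu s\ge1$ separately, we get from \eqref{semi1}
\begin{equation}\label{OU}
\sum_{|\beta|\le3}|\partial^\beta\widehat{e^{\nu sL}f}(\eta)|\lesssim\jap\eta^{-j}e^{-b(s)|\eta|^2/4}[f]_j,\qquad 0\le j\le4 .
\end{equation}

\subsection{Energy estimates}

The vector fields $Z=(\nabla_x,\nabla_v+t\nabla_x)$ commute with $\partial_t+v\cdot\nabla_x$ and with $\nabla_v$. Their symbol is $i(k,\eta+kt)$. Define
\[
\norm f_{j,l}^2=\sum_{|\alpha|\le j}\norm{\jap v^{l-|\alpha|}Z^\alpha f}_2^2,\qquad
\cE_j=\norm h_{j,m}^2,\qquad \cD_j=\norm{\nabla_vh}_{j,m}^2 .
\]
For a function $\phi$ of $x$, let $|\phi|_j=\sum_{|\alpha|\le j}\norm{Z^\alpha\phi}_2$. If $\phi_0=0$, then $|\phi|_j\approx\jap t^j\norm\phi_{H^j}$.

Local existence and uniqueness, with $\cE_N$ continuous and $\cD_N$ integrable in time, follow in the standard way from the energy estimate of \S\ref{sec:high}. The solution continues as long as $\cE_N$ is bounded and $\varrho,1+p\ge1/2$ (compare \cite[Lemma 2.1]{B}). We omit this routine step and prove a priori estimates.

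Fix $\kappa\in(0,1/30]$. Let $[0,t^*]$ be an interval on which
\begin{subequations}\label{boot}
\begin{align}
\cE_{N-1}^{1/2}+\jap t^{-3/4}\Big(\cE_N+\nu\int_0^t\cD_N\Big)^{1/2}&\le B\eps e^{B\nu t},\label{H1}\\
\norm{h_{\neq}}_{L^2_q}&\le B\eps e^{-\delta\Theta(t)}.\label{H2}
\end{align}
\end{subequations}

\begin{proposition}\label{prop:boot}
Choose $\delta$ small, then $B$ large, then $c_0$ small, and then $\nu_0$ small. If $\nu\le\nu_0$ and $\eps\le c_0\nu^{1/3}\Lambda^2$, then \eqref{boot} holds on $[0,t^*]$ with the right-hand sides halved.
\end{proposition}

Until this is proved, implicit constants do not depend on $B$, and constants that do are written $C_B$.

\begin{lemma}\label{lem:cons}
Let $\delta_1=\delta/(2Nm)$. Under \eqref{boot},
\begin{align}
\norm{h_{\neq}}_{N-2,m-1}&\le C_B\eps e^{-\delta_1\Theta},\label{low}\\
|\bc|_j&\le C_B\eps\jap t^{j+2-N}e^{-\delta_1\Theta}\qquad(j\le N-2),\label{cdec}\\
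\norm{h_0}_{N-5,m-2}&\lesssim\eps e^{-2\nu t},\label{zero}\\
\norm{h_{\neq}}_X&\le C_B\jap t^{n+5}e^{B\nu t}\big(\eps\norm{h_{\neq}}_{L^2_q}\big)^{1/2}.\label{Xint}
\end{align}
Moreover $|\bc|_j\lesssim\cE_j^{1/2}$ for $j\le N$.
\end{lemma}

\begin{proof}
For $|\alpha|\le N-2$, interpolate $\norm{Z^\alpha h_{\neq}}_2$ between $\norm{h_{\neq}}_2$ and $\cE_{N-1}^{1/2}$. Then use H\"older's inequality between the weights $1$ and $\jap v^{m-|\alpha|}$. This bounds the left side of \eqref{low} by $C_B\eps e^{B\nu t-2\delta_1\Theta}$, which proves \eqref{low}.

The operators $Z$ commute with integration in $v$, so $|(\rho,J,M_{\neq})|_j\lesssim\norm{h_{\neq}}_{j,m-1}$ for $j\le N$. Together with \eqref{p0} and the product rule, this gives \eqref{cdec} and the last claim. Estimate \eqref{Xint} is interpolation between $L^2_q$ and $H^{2n+10}_{q+2}$.

For \eqref{zero} we use the following result of Gallay and Wayne \cite[Appendix A]{GW}. If $l>n/2+2$ and $\int f\dd v=0$, $\int vf\dd v=0$, then
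\[
\norm{e^{sL}f}_{H^j_l}\lesssim e^{-2s}\norm f_{H^j_l}.
\]
(For $s\le1$, combine their estimate with $\partial_v^\alpha e^{sL}=e^{|\alpha|s}e^{sL}\partial_v^\alpha$.) By conservation of mass and momentum, this applies to $h_0(0)$ and to $\cN_0=\partial_th_0-\nu Lh_0$. Since $(E\mu)_0=0$ and $\partial_v^\alpha f_0=((\nabla_v+t\nabla_x)^\alpha f)_0$,
\begin{align*}
\norm{\cN_0}_{N-5,m-2}&\lesssim|E|_{N-4}\cE_{N-1}^{1/2}+\nu|\bc|_{N-4}\big(1+\jap t\cE_{N-1}^{1/2}\big)\\
&\le C_B\eps\big(\eps\jap t^{-2}+\nu\jap t^{-1}\big)e^{B\nu t-\delta_1\Theta}.
\end{align*}
The integral of $e^{2\nu t}$ times the right side is $o(\eps)$. Duhamel's formula now gives \eqref{zero}.
\end{proof}

Theorem \ref{thm1} follows from Proposition \ref{prop:boot} and Lemma \ref{lem:cons}, with $\delta_1$ in place of $\delta$. For $u$ and $\vartheta$, use $u=J/\varrho$, $\vartheta-1=(p-\rho)/\varrho$ and \eqref{p0}.

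We record three consequences of Lemma \ref{lem:cons} and Sobolev embedding. First,
\begin{equation}\label{L1}
\norm{Z^\alpha\bc}_\infty+\norm{\hat E}_{\ell^1}\le C_B\eps\jap t^{-4}\qquad(|\alpha|\le N/2).
\end{equation}
Second, let $\alpha=\alpha'+\alpha''$ with $|\alpha|\le N$ and $|\alpha'|>N/2$. Then
\begin{equation}\label{L2}
\big\|\jap v^{m-|\alpha|}\big(|\nabla_vZ^{\alpha''}h|+\jap v|Z^{\alpha''}h|\big)\big\|_{L^\infty_xL^2_v}\le\Omega(t):=C_B\eps\big(1+te^{-\delta_1\nu^{1/3}t}\big).
\end{equation}
The factor $t$ comes from $\nabla_v=(\nabla_v+t\nabla_x)-t\nabla_x$ and affects only $h_{\neq}$. Note that $\Omega\le\jap t^\kappa$ and $\nu\int_0^t\Omega^2\le1+\nu t$. Third, for $|\beta|\le3$,
\begin{equation}\label{L3}
|\partial^\beta\hat h(t,j,\eta)|\le C_B\eps\jap{j,\eta+jt}^{-n-5}\cdot
\begin{cases}(1+\nu^{1/3}t)^{-2},&j\ne0,\\1,&j=0.\end{cases}
\end{equation}

\section{Density estimates}\label{sec:dens}

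\subsection{Linearized Landau damping with collisions}

For $k\neq0$, we collect the moments of a function $f$ in the vector
\[
\bm_k[f]=\big(\hat\rho[f],\ \nu^{1/2}\hat J[f],\ \nu^{1/2}\hat M[f]\big)(k)\in\mathbb C^{n+2},
\]
and we let $\be=(1,0,\dots,0)$. By \eqref{semi1},
\begin{equation}\label{mom}
\bm_k[e^{s\cA}f]=S_k(s)\hat f(k,a(s)k)\,\be+O\Big(\nu^{1/2}S_k(s)^{1/2}\sum_{|\beta|\le2}|\partial^\beta\hat f(k,a(s)k)|\Big).
\end{equation}
Given $G=G(\tau,v)$, define a matrix $\K_k[G](t,\tau)$ by
\[
\K_k[G](t,\tau)\,\bm_k=\bm_k\Big[e^{s\cA}\nabla_v\cdot\big(-EG+\nu(M\nabla_vG+\rho vG-JG)\big)(\tau)\Big].
\]
Here $E,\rho,J,M$ are the multiples of $e^{ik\cdot x}$ determined by the vector $\bm_k$. Since $\hat E=-ik|k|^{-2}\hat\rho$, formula \eqref{mom} gives, with $\eta=a(s)k$,
\begin{equation}\label{ker}
\K_k[G]=-a(s)S_k(s)\hat G(\tau,\eta)\,\be\be^{\mathsf T}+O\Big(\nu^{1/2}S_k(s)^{1/2}\jap\eta^2\sum_{|\beta|\le3}|\partial^\beta\hat G(\tau,\eta)|\Big).
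\end{equation}
The kernel $\K_k[\mu]$ depends only on $s$. We also set $K_k(s)=a(s)S_k(s)\hat\mu(a(s)k)$.

\begin{lemma}\label{lem:lin}
(a) For every $\gamma>0$, the kernels $K_k$ and $\K_k[\mu]$ converge in $L^1(e^{\gamma s}\dd s)$ to $se^{-|k|^2s^2/2}$ and $-se^{-|k|^2s^2/2}\be\be^{\mathsf T}$ as $\nu\to0$, uniformly in $k$.

(b) If $\gamma<\gamma_L$, the solution of $\bm=\mathbf f+\K_k[\mu]*\bm$ is $\mathbf f+\mathcal R_k*\mathbf f$, where $\sup_k\int_0^\infty e^{\gamma s}|\mathcal R_k|\dd s\lesssim_\gamma1$. The same holds for the scalar equation $\rho+K_k*\rho=f$.
\end{lemma}

\begin{proof}
By \eqref{S}, the range $s\ge1/\nu$ is negligible. On $s\le1/\nu$ we have $a(s)\approx s$. Hence the error in \eqref{ker} has norm $O(\nu^{1/2})$, and $K_k$ has norm $O(|k|^{-2})$. Dominated convergence for each fixed $k$ gives (a).

The Paley-Wiener theorem \cite[Ch.~2, Theorem 4.1]{GLS} says that a kernel $K\in L^1(\R_+)$ has an $L^1$ resolvent if $1+\int_0^\infty e^{-\lambda s}K\dd s\ne0$ for $\operatorname{Re}\lambda\ge0$. Apply it to $e^{\gamma s}se^{-|k|^2s^2/2}$ for finitely many $k$, and use a Neumann series for large $k$. This proves (b) for the limiting kernels. Part (a) and another Neumann series finish the proof.
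\end{proof}

\subsection{The field at top order}

The growth caused by echoes is absorbed by the increasing weight
\[
w(t)=(1+t)^\kappa\exp\big(\kappa\Lambda\chi(\nu^{1/3}t)\big),\qquad \chi(y)=\frac{\sqrt y}{1+\sqrt y}.
\]
Treating $t\le\nu^{-1/4}$ and $t\ge\nu^{-1/4}$ separately shows that $w(t)\lesssim\jap t^{5\kappa}$. Also $w(T)\le\nu^{-2\kappa}$.

\begin{lemma}\label{lem:field}
For $t_1=\min(T,t^*)$ we have $\int_0^{t_1}w^{-2}|E|_N^2\dd t\lesssim\eps^2$.
\end{lemma}

\begin{proof}
Let $\cF=\nu\cG-Eh$ and $\eta=a(s)k$. By \eqref{heq} and \eqref{semi},
\begin{equation}\label{volt}
\hat\rho+K_k*\hat\rho=S_k(t)\hat h_{in}(k,a(t)k)+\int_0^tS_k(s)\,i\eta\cdot\hat\cF(\tau,k,\eta)\dd\tau .
\end{equation}
Set $U_k(t)=|k|^{N-1}\jap t^N|\hat\rho(t,k)|/w(t)$. We must show that $\norm U\lesssim\eps$, where $\norm\cdot$ is the norm of $L^2([0,t_1];\ell^2_k)$. Since
\[
\jap t^N/w(t)\lesssim\jap s^N\jap\tau^N/w(\tau),
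\]
Lemma \ref{lem:lin} bounds $\norm U$ by the same weighted norm of the right side of \eqref{volt}.

For $t\le T$ we have $|k|\jap t\approx\jap{k,\eta+k\tau}$ and $\partial_t|\eta|\approx|k|$. By \eqref{trace}, the initial data contribute $O(\eps)$. It remains to estimate
\begin{equation}\label{src}
\int_0^t\frac{a(s)}{w(t)}\jap{k,\eta+k\tau}^N|\hat\cF(\tau,k,\eta)|\dd\tau .
\end{equation}

\emph{Collision terms.} By \eqref{L1}, \eqref{L2} and the Leibniz rule,
\[
\norm\cG_{N,m-1}\lesssim(1+\Omega)\cE_N^{1/2}+C_B\eps\jap\tau^{-4}\cD_N^{1/2}.
\]
By Minkowski's inequality and \eqref{trace}, the contribution of $\nu\cG$ is at most a constant times
\begin{equation}\label{Gbd}
\nu T\int_0^{t_1}\norm\cG_{N,m-1}\dd\tau\le C_B\big(\nu T^{11/4+\kappa}\eps+\nu^{1/2}T\eps^2\big)=o(\eps).
\end{equation}

\emph{Derivatives on $h$.} Write $\widehat{Eh}(k,\eta)=\sum_j\hat E(k-j)\hat h(j,\eta)$ and use
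\begin{equation}\label{split}
\jap{k,\eta+k\tau}^N\lesssim\jap{j,\eta+j\tau}^N+\big(|k-j|\jap\tau\big)^N .
\end{equation}
We have $a(s)/w(t)\le T^{1-\kappa}$. By Minkowski's inequality in $\tau$ and $k-j$, and by \eqref{trace}, the first term of \eqref{split} contributes at most
\[
CT^{1-\kappa}\int_0^{t_1}\norm{\hat E}_{\ell^1}\cE_N^{1/2}\dd\tau\le C_BT^{1-\kappa}\eps^2=o(\eps).
\]

\emph{Derivatives on $E$.} The second term of \eqref{split} contributes
\[
\sum_j\int_0^t\mathcal K_{k,j}(t,\tau)U_{k-j}(\tau)\dd\tau,\qquad
\mathcal K_{k,j}=a(s)\frac{w(\tau)}{w(t)}|\hat h(\tau,j,\eta)| .
\]
Put $\xi=|k|a(s)-|j|\tau$, so that $|\eta+j\tau|\ge|\xi|$. We claim that
\begin{equation}\label{echo}
\mathcal K_{k,j}\le C_B\big(\eps+c_0\kappa^{-2}\big)|k|\jap j^{-n-1}\jap\xi^{-2}.
\end{equation}
If $|\xi|\ge|j|\tau/2$, then $a(s)\le3|\xi|$, and \eqref{echo} follows from \eqref{L3}.

Otherwise $j\ne0$, $a(s)\le2|j|\tau/|k|$ and $s\ge\tau/(2|k|)$. With $y=\nu^{1/3}\tau$, the last inequality gives
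\[
\log\frac{w(t)}{w(\tau)}\gtrsim\frac{\kappa\Lambda\sqrt y}{|k|(1+y)},\qquad\text{hence}\qquad
\frac{w(\tau)}{w(t)}\lesssim\frac{|k|^2(1+y)^2}{\kappa^2\Lambda^2y}.
\]
The factor $(1+y)^2$ is cancelled by \eqref{L3}, and $\eps\tau/(\Lambda^2y)\le c_0$. So \eqref{echo} holds in this case too.

Both $|\partial_t\xi|$ and $|\partial_\tau\xi|$ are at least $|k|/2$. By Schur's test, the kernel $|k|\jap\xi^{-2}$ is therefore bounded on $L^2(0,t_1)$, uniformly in $k$ and $j$. Summing in $j$, this last contribution is at most $C_B(\eps+c_0\kappa^{-2})\norm U$. It is absorbed when $c_0$ is small.
\end{proof}

\subsection{The spatial average at top order}

The constant in $\ell(t)$ depends on the exact regularity of $h_0$, so \eqref{zero} is not enough for Theorem \ref{thm2}. At frequencies below $T$ no derivative is lost.

\begin{lemma}\label{lem:avg}
For $t\le\min(T,t^*)$, $|\omega|=1$ and $|\beta|\le3$,
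\[
\Big(\int_0^T\jap r^{2N}|\partial^\beta\hat h_0(t,r\omega)|^2\dd r\Big)^{1/2}\le\eps\nu^{-3\kappa}.
\]
\end{lemma}

\begin{proof}
Use Duhamel's formula with $\cN_0=\nabla_v\cdot\cF_0$, and apply \eqref{semi1}. The data contribute $O(\eps)$ by \eqref{trace}. With $\eta'=e^{-\nu s}r\omega$, the rest is bounded by the $L^2_r(0,T)$ norm of
\[
CT\int_0^t\jap{\eta'}^N\sum_{|\beta|\le3}|\partial^\beta\hat\cF(\tau,0,\eta')|\dd\tau .
\]
Since $q-4>(n-1)/2$, we may apply \eqref{trace} to $Z^\alpha(v^\beta\cG)$ and $Z^\alpha(v^\beta h)$. By \eqref{Gbd}, the collision terms contribute $o(\eps)$.

Split $Eh$ by \eqref{split} with $k=0$. The first part contributes at most $C_BT\eps^2$. By \eqref{L3}, the second part is at most
\[
C_BT\eps\sum_j\jap j^{-n-1}\int_0^t\jap{re^{-\nu s}-|j|\tau}^{-2}\big(|j|\jap\tau\big)^N|\hat E(\tau,-j)|\dd\tau .
\]
The $r$ and $\tau$ derivatives of $re^{-\nu s}-|j|\tau$ have modulus at least $1/2$. Schur's test and Lemma \ref{lem:field} bound the $L^2_r$ norm by $C_BT\eps^2w(T)$. Since $T\eps\le\Lambda^3$, the lemma follows.
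\end{proof}

\section{Estimates on the distribution function}\label{sec:dist}

\subsection{High norm estimate}\label{sec:high}

We improve \eqref{H1}. Let $j\in\{N-1,N\}$, $|\alpha|\le j$ and $w_\alpha=\jap v^{m-|\alpha|}$. We have
\begin{multline*}
(\partial_t+v\cdot\nabla_x)Z^\alpha h=-Z^\alpha(E\cdot\nabla_vF)\\
+\nu\nabla_v\cdot Z^\alpha\big((1+p)\nabla_vh+\varrho vh-Jh+((\rho-p)v-J)\mu\big).
\end{multline*}
Pair this with $w_\alpha^2Z^\alpha h$. There are four kinds of terms.

The flux $(1+p)\nabla_vZ^\alpha h$ contributes at most $-\frac34\nu\norm{w_\alpha\nabla_vZ^\alpha h}_2^2+C\nu\cE_j$.

The flux $\varrho vZ^\alpha h$ and the term $E\cdot\nabla_vZ^\alpha h$ are transport terms. After integration by parts they contribute $O((\nu+\norm E_\infty)\cE_j)$.

In the other collision terms, move $\nabla_v$ onto $w_\alpha^2Z^\alpha h$. If at most $N/2$ derivatives fall on the coefficient, use \eqref{L1}. Otherwise use \eqref{L2} and $|\bc|_j\lesssim\cE_j^{1/2}$. The extra factor $v$ is harmless, since $\jap vw_\alpha\le w_{\alpha''}$ when $|\alpha''|<|\alpha|$. So $w_\alpha$ times the remaining flux has $L^2$ norm at most
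\[
C(1+\Omega)\cE_j^{1/2}+C_B\eps\cD_j^{1/2}.
\]

In the same way, $w_\alpha$ times the remaining field terms has $L^2$ norm at most
\[
C_B\eps\jap t^{-3}\cE_j^{1/2}+C(1+\Omega)|E|_j .
\]
Here one power of $\jap t$ was used to write $\nabla_v$ in terms of $Z$.

Summing over $\alpha$, we obtain
\[
\frac{\mathrm d}{\mathrm dt}\cE_j+\nu\cD_j\lesssim\big(\nu+\nu\Omega^2+\jap t^{-3}\big)\cE_j+\jap t^\kappa|E|_j\cE_j^{1/2}.
\]
By Gronwall's inequality,
\begin{equation}\label{gron}
\Big(\cE_j+\nu\int_0^t\cD_j\Big)^{1/2}\lesssim e^{C\nu t}\Big(\eps+\int_0^t\jap\tau^{\kappa+j-N}|E|_N\dd\tau\Big).
\end{equation}
On $\tau\le T$, Lemma \ref{lem:field} and Cauchy-Schwarz bound the integral by $C\eps\jap t^{1/2+6\kappa}$ for $j=N$, and by $C\eps$ for $j=N-1$. On $\tau\ge T$ we have $\Theta\ge\Lambda\nu^{1/3}\tau$. There \eqref{cdec} and \eqref{H1} give
\[
|E|_N\lesssim\jap\tau^N\norm\rho_2^{1/N}\norm\rho_{H^N}^{1-1/N}\le\eps\jap\tau^{-3}.
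\]
Since $1/2+6\kappa\le3/4$, the left side of \eqref{H1} is at most $C\eps e^{C\nu t}$, with $C$ independent of $B$. This improves \eqref{H1} when $B\ge2C$.

\subsection{Decay up to time $T$}

\begin{lemma}\label{lem:first}
For $t\le\min(T,t^*)$ we have $\norm{h_{\neq}(t)}_{L^2_q}\lesssim\eps\big(e^{-\nu t^3/3}+\nu^d\big)$.
\end{lemma}

\begin{proof}
Consider \eqref{semi1} with $s=t-\tau$ and $k\ne0$. Suppose that $\tau$ and $|\eta'+k\tau|$ are both at most $\nu^{-1/6}$. Then $|\eta'-a(r)k|\ge\tau+r-2\nu^{-1/6}$ for $r\le T$, and so
\[
(1-b(s))Q\ge(1-\nu T)\big(\tfrac13\nu t^3-O(\nu^{5/6}T^2)\big)\ge\tfrac13\nu t^3-o(1).
\]
Otherwise $\nu^d\jap\tau^{6d}\jap{\eta'+k\tau}^{6d}\ge1$. In all cases,
\[
e^{-(1-b(s))Q}\lesssim\big(e^{-\nu t^3/3}+\nu^d\big)\jap\tau^{6d}\jap{k,\eta'+k\tau}^{6d}.
\]
Duhamel's formula therefore gives
\[
\norm{h_{\neq}(t)}_{L^2_q}\lesssim\big(e^{-\nu t^3/3}+\nu^d\big)\Big(\eps+\int_0^t\jap\tau^{6d}\sum_{|\alpha|\le6d}\norm{Z^\alpha\cN}_{L^2_q}\dd\tau\Big).
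\]
By \S\ref{sec:high}, $\cE_{N-1}^{1/2}\lesssim\eps$ on $[0,T]$. Hence
\[
\norm{Z^\alpha\cN}_{L^2_q}\lesssim|\bc|_{6d+n}\big(1+\jap\tau^2\cE_{N-1}^{1/2}\big)\lesssim\eps\jap\tau^{6d+n+3-N}.
\]
The integral is $O(\eps)$ because $N\ge12d+n+5$.
\end{proof}

\section{Long-time moment estimates}\label{sec:late}

\subsection{Time weights}

Let
\[
\gamma_1(t)=\min\{\sqrt{\nu t\Lambda},1\},\qquad \Xi(t)=t\gamma_1(t).
\]
Then $\Theta\le\Xi\le\Theta+\Lambda$, and $\Theta=\Xi$ when $\nu t^3\ge\Lambda$.

Fix a starting time $T_0\ge0$ and constants $\Gamma>0$ and $\gamma<\gamma_L$. A \emph{weight} is a Lipschitz function $\psi$ on $[T_0,\infty)$ such that
\[
\psi(T_0)=0,\qquad 0\le\psi'\le\min\{\Gamma\gamma_1,\gamma\}.
\]

\begin{lemma}\label{lem:weight}
For every $c>0$ there is $C$, depending only on $c$, such that for $T_0\le r\le\tau\le t$,
\begin{multline*}
\exp\big(\psi(t)-\psi(\tau)-c\,a(s)^2(\nu s+b(\tau-r))\big)\\
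\le W(r):=\exp\big(C\Gamma^2\Lambda+C\Gamma^{3/2}\sqrt{\Lambda\Xi(r)}\big).
\end{multline*}
\end{lemma}

\begin{proof}
We have $\psi(t)-\psi(\tau)\le\Gamma\gamma_1(t)s$. If $s\ge1/\nu$, the exponent is negative, so assume $s\le1/\nu$. Then $a(s)\approx s$.

If $r\le t/2$, then $\nu s+b(\tau-r)\gtrsim\min(\nu t,1)$. Maximizing in $s$ bounds the exponent by
\[
C\Gamma^2\gamma_1(t)^2/\min(\nu t,1)\le C\Gamma^2\Lambda .
\]
If $r\ge t/2$, then $\gamma_1(t)\le2\gamma_1(r)$. Keeping only the term $\nu s^3$ bounds the exponent by $C\Gamma^{3/2}(\gamma_1(r)^3/\nu)^{1/2}$. Finally, $\gamma_1(r)^3/\nu\le\Lambda\Xi(r)$.
\end{proof}

We fix $c\le1/12$ so that it is at most half the constant in \eqref{semi2}. By Young's inequality,
\begin{equation}\label{W}
W(r)\le\nu^{-C(\Gamma^2+\Gamma^3/\sigma)}e^{\sigma\Xi(r)}\qquad\text{for every }\sigma>0 .
\end{equation}

Let $G(t)=e^{\nu(t-T_0)L}F_0(T_0)$ and $\bm_k(t)=\bm_k[h(t)]$. We compare $\bm$ with the solution of
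\begin{equation}\label{mlin}
\bm^{lin}_k(t)=\bm_k[e^{(t-T_0)\cA}h(T_0)]+\int_{T_0}^t\K_k[G](t,\tau)\bm^{lin}_k(\tau)\dd\tau .
\end{equation}
On a time interval that starts at $T_0$, define
\begin{gather*}
\norm\bm_\psi=\sup_{t,\,k\ne0}\jap k^{n+1}e^{\psi(t)}|\bm_k(t)|,\qquad
I=W(T_0)\norm{h_{\neq}(T_0)}_X,\\
\zeta=\sup_r\jap r^2W(r)\norm{h_{\neq}(r)}_X,\qquad
\iota=\sup_{t,\,k\neq0}\int_{T_0}^te^{\psi(t)-\psi(\tau)}\big|\K_k[G-\mu](t,\tau)\big|\dd\tau .
\end{gather*}
By \eqref{ker}, \eqref{OU} and \eqref{zero},
\begin{equation}\label{crude}
|\K_k[G-\mu]|\lesssim\eps\jap{a(s)}^{-2}S_k(s)^{1/2}e^{-b(\tau-T_0)a(s)^2/4}.
\end{equation}
Lemma \ref{lem:weight} with $r=T_0$ then gives $\iota\lesssim\eps W(T_0)$.

\begin{proposition}\label{prop:late}
Assume \eqref{boot}, and suppose that $\zeta\le\nu$ and $\iota=o(1)$. Then
\[
\norm\bm_\psi\lesssim I,\qquad
\norm{\bm-\bm^{lin}}_\psi\lesssim\nu^{-1/3}\zeta I,\qquad
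\norm{h_{\neq}(t)}_{L^2_q}\lesssim\nu^{-1/3}W(t)e^{-\psi(t)}I .
\]
\end{proposition}

\begin{proof}
It suffices to work on compact time intervals, where $\norm\bm_\psi$ is finite. Write
\[
F-G=\tilde h=h_{\neq}+\tilde h_0,\qquad \tilde h_0(\tau)=\int_{T_0}^\tau e^{\nu(\tau-r)L}\cN_0(r)\dd r .
\]
Then $\bm$ solves \eqref{mlin} with the additional source $\int_{T_0}^t\bm_k[e^{s\cA}\cN'(\tau)]\dd\tau$, where
\[
\cN'=\nabla_v\cdot\big(-E\tilde h+\nu(p\nabla_v\tilde h+\rho v\tilde h-J\tilde h)\big)+\nu(p-M)\Delta_vG .
\]
Functions of $x$ with $\sup_k\jap k^{n+1}|\hat\phi(k)|<\infty$ form an algebra. By \eqref{p0}, the functions $E,\nu\rho,\nu J,\nu p$ have norm $O(e^{-\psi}\norm\bm_\psi)$ in this algebra. The quadratic term $\nu(p-M)$ has norm $O(\norm{h_{\neq}}_Xe^{-\psi}\norm\bm_\psi)$. Since $\norm F_X\lesssim1$, we also have $[\cN_0]_2\lesssim\norm{h_{\neq}}_X$.

Using \eqref{mom} and \eqref{OU}, we find
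\begin{multline*}
\jap k^{n+1}\big|\bm_k[e^{s\cA}\cN'(\tau)]\big|\lesssim e^{-\psi(\tau)}\norm\bm_\psi\,e^{-\nu sa(s)^2/6}\\
\times\Big(\norm{h_{\neq}(\tau)}_X+\int_{T_0}^\tau e^{-b(\tau-r)a(s)^2/4}\norm{h_{\neq}(r)}_X\dd r\Big).
\end{multline*}
Multiply by $e^{\psi(t)}$ and apply Lemma \ref{lem:weight}, with $r=\tau$ for the first term. This leaves a factor $e^{-\nu sa(s)^2/12}$, whose integral in $s$ is $O(\nu^{-1/3})$. So the additional source has norm $O(\nu^{-1/3}\zeta\norm\bm_\psi)$. In the same way, the first term on the right of \eqref{mlin} has norm $O(I)$.

Since $\psi(t)-\psi(\tau)\le\gamma s$, Lemma \ref{lem:lin}(b) inverts $1-\K[\mu]*$ boundedly in the norm $\norm\cdot_\psi$. The kernel $\K[G-\mu]$ has operator norm at most $\iota$. This proves the first two estimates.

For the third, note that $\norm{\cN(\tau)}_{L^2_q}\lesssim e^{-\psi(\tau)}\norm\bm_\psi$. Apply Duhamel's formula from time $T_0$, together with \eqref{semi2} and Lemma \ref{lem:weight} with $r=\tau$.
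\end{proof}

\subsection{End of the bootstrap}

We improve \eqref{H2}. Take $T_0=(3d\Lambda/\nu)^{1/3}$ and $\delta\le1/3$. For $t\le T_0$, the improvement follows from Lemma \ref{lem:first} when $B$ is large.

For $t\ge T_0$ we have $\norm{h_{\neq}}_{L^2_q}\lesssim\eps\nu^d$. This follows from Lemma \ref{lem:first} if $t\le T$, and from \eqref{H2} if $t\ge T$. Take the geometric mean with \eqref{H2} and use \eqref{Xint}. Since $d/4=n+9$, we obtain
\[
\norm{h_{\neq}(t)}_X\le\eps\nu^4\jap t^{-2}e^{-\delta\Xi(t)/8}\qquad(t\ge T_0).
\]
Choose $\psi=2\delta(\Xi-\Xi(T_0))$ and $\Gamma=3\delta\le\gamma_L/2$. Note that $\Xi(T_0)=\sqrt{3d}\,\Lambda$. By \eqref{W}, if $\delta$ is small in terms of $n$, then
\[
W(r)\le\nu^{-1/4}e^{\delta\Xi(r)/8},\qquad W(T_0)\le\nu^{-1/4},\qquad e^{2\delta\Xi(T_0)}\le\nu^{-1/4}.
\]
Hence $\zeta\le\nu$, $\iota\lesssim\eps\nu^{-1/4}=o(1)$ and $I\le\eps\nu^3$. Proposition \ref{prop:late} gives
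\[
\norm{h_{\neq}(t)}_{L^2_q}\lesssim\nu^{-5/6}I\,e^{-15\delta\Xi(t)/8},
\]
which is smaller than $\eps e^{-\delta\Theta(t)}$. This completes the proofs of Proposition \ref{prop:boot} and Theorem \ref{thm1}.

\subsection{The sharp weight}\label{sec:sharp}

From now on $\nu^A\le\eps\le c_0\nu^{1/3}\Lambda^2$, and constants may depend on $A$ and $B$. We may assume $\theta\le1/4$, and we take $\kappa=\theta/20$. It suffices to prove Theorem \ref{thm2} with $C\theta$ in place of $\theta$, where $C$ is an absolute constant. All other constants may depend on $\theta$.

For $t\ge1$ we have $\Lambda/4\le\ell(t)\lesssim\Lambda$. Hence $\Phi'\approx\gamma_1$ and $\Phi\approx\Xi$ there. The function $\Phi'$ is nondecreasing.

\begin{lemma}\label{lem:sharp}
Let $T_0=(A_0\Lambda/\nu)^{1/3}$ with $A_0\ge0$. Let $T_1=(A_1\Lambda/\nu)^{1/3}$ with $A_1$ large in terms of $A_0$ and $\theta$. Then the weight
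\[
\psi(t)=(1-\theta)\big(\Phi(t)-\Phi(T_1)\big)_+
\]
satisfies $\iota=o(1)$, uniformly over admissible data of size $\eps$.
\end{lemma}

\begin{proof}
For $t\le T_1$ the weight vanishes, and \eqref{crude} gives a contribution $O(\eps)$. Let $t\ge T_1$ and $\theta'=\theta/6$, and assume $T_0\le\theta'T_1$. We have
\[
\psi(t)-\psi(\tau)\le(1-\theta)\Phi'(t)s .
\]

\emph{Case $s\ge\theta't$.} If $A_1$ is large, then $\Phi'(t)\le\nu a(s)^2/12$. The weight is absorbed by $S_k^{1/4}$, and \eqref{crude} gives $O(\eps)$.

\emph{Case $s\le\theta't$ and $\nu t\ge\theta'$.} Here $b(\tau-T_0)\gtrsim1$. So $e^{\gamma_Ls}$ is absorbed by $S_k^{1/4}e^{-b(\tau-T_0)a(s)^2/4}$, and we again get $O(\eps)$.

\emph{Case $s\le\theta't$ and $\nu t\le\theta'$.} Write $\ell=\ell(t)$ and
\[
R=\sqrt{\frac\ell{\nu t}},\qquad \eta=a(s)k,\qquad y=\frac{|\eta|}R,\qquad \eta'=e^{-\nu(\tau-T_0)}\eta .
\]
With $b=b(\tau-T_0)$ we have $(1-b)b\ge(1-4\theta')\nu t$. Also $s\le|\eta|/(1-\theta')$. By \eqref{ker} and \eqref{semi1},
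\[
e^{\psi(t)-\psi(\tau)}|\K_k[G-\mu]|\lesssim e^{\ell f(y)}\big(\jap\eta+\nu^{1/2}\jap\eta^2\big)\sum_{|\beta|\le3}|\partial^\beta\hat h_0(T_0,\eta')|,
\]
where
\[
f(y)=\frac{2(1-\theta)}{1-\theta'}\,y-(1-4\theta')y^2\le\frac{(1-\theta)^2}{1-6\theta'}=1-\theta .
\]
If $y\le1/\Lambda$, then $\ell f(y)\lesssim1$. If $|\eta|\ge T$, then $y\gtrsim\Lambda^{2/3}$ and $f(y)\le0$. These two ranges contribute $O(\eps)$, because $[h_0(T_0)]_4\lesssim\eps$.

On the remaining range, $R/\Lambda\le|\eta|\le T$, we have $\nu^{1/2}\jap\eta\le1$ and $|\eta|/2\le|\eta'|\le|\eta|$. Moreover
\[
\eta'=\big(a(t-T_0)-a(\tau-T_0)\big)k,
\]
so $\eta'$ moves along a fixed ray with speed at least $1/2$ as $\tau$ varies. By Cauchy-Schwarz and Lemma \ref{lem:avg}, this range contributes at most
\[
Ce^{(1-\theta)\ell}\,\eps\nu^{-3\kappa}(R/\Lambda)^{3/2-N}\lesssim\Lambda^N\nu^{-3\kappa}e^{-\theta\ell}.
\]
Here we used $\eps R^{3/2-N}\le\eps(\nu t)^{(2N-3)/4}=e^{-\ell}$. The result is $o(1)$, since $\theta\ell\ge5\kappa\Lambda$.
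\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
By \eqref{H2}, \eqref{Xint} and \eqref{W},
\[
\jap r^2W(r)\norm{h_{\neq}(r)}_X\le\nu^{-C}e^{-\delta\Xi(r)/8}\qquad(r\ge0),
\]
with $C$ independent of $A_0$. Choose $A_0$ so large that the right side is at most $\nu$ for $r\ge T_0$. Then Proposition \ref{prop:late} applies with the weight of Lemma \ref{lem:sharp}. Using \eqref{W} once more, together with $\Phi(T_1)\lesssim\Lambda$, we get
\[
\norm{E(t)}_2+\norm{h_{\neq}(t)}_{L^2_q}\le\nu^{-C}e^{-(1-2\theta)\Phi(t)}\qquad(t\ge T_0).
\]
If $\nu t^3\ge C_1\Lambda$ with $C_1$ large, then $\nu^{-C}\le e^{\theta\Phi(t)}$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $e_1=(1,0,\dots,0)\in\mathbb Z^n$.

\subsection{Early times}\label{sec:early}

Let $h_{in}$ be real, with spatial modes $\pm e_1$ only. Take $\hat h_{in}(e_1,\cdot)$ to be $c\eps$ times a fixed smooth bump supported in $|\eta+2e_1|\le1/2$. By \eqref{semi}, the Fourier transform of $e^{t\cA}h_{in}$ vanishes near $\eta=0$ for every $t\ge0$. So all its moments vanish, $\cN=0$, and $h=e^{t\cA}h_{in}$ solves \eqref{heq} exactly. For $t\le T$, on the support of its Fourier transform,
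\[
Q\le\tfrac13\nu e^{2\nu t}(t+3)^3=\tfrac13\nu t^3+o(1).
\]
Therefore
\begin{equation}\label{early}
\fD(t)\gtrsim\eps e^{-\nu t^3/3}\qquad(t\le T).
\end{equation}
Together with Lemma \ref{lem:first}, this proves Theorem \ref{thm2}(i).

\subsection{Reduction to a linear problem}

Let $G_{in}(v)$ be admissible of size $\eps/2$. Let $\phi=\phi_{\neq}$ be real, with $\norm\phi_{H^N_m}=1$. Denote by $\bm^\phi$ the solution of \eqref{mlin} with $T_0=0$, $G=e^{\nu tL}G_{in}$ and $h(0)$ replaced by $\phi$. Let $\hat\rho^\phi$ be its first component.

\begin{lemma}\label{lem:transfer}
Suppose that for some $t$ and some $k$ with $0<|k|\lesssim1$,
\[
|\hat\rho^\phi(t,k)|\ge e^{-\Phi(t)-Y},\qquad Y\ge\theta\Phi(t)+C_2\Lambda,
\]
where $C_2$ is a large constant. Then some admissible datum of size $\eps$ gives $\norm{E(t)}_2\ge e^{-\Phi(t)-26Y}$.
\end{lemma}

\begin{proof}
Let $z=e^{-24Y}$, and let $\mu'$ be the centered Maxwellian of temperature $1/2$. Take
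\[
F_{in}=G_{in}+z\phi-\frac{2z^2}n\norm{E[\phi]}_2^2\,(\mu-\mu'),
\]
where $E[\phi]$ is the field generated by $\phi$. The last term restores \eqref{norml}. Since $z\le\nu^{24C_2}$, this datum is admissible of size $\eps$.

Use the weight of Lemma \ref{lem:sharp} with $T_0=0$. Below, $C$ does not depend on $C_2$. We have $I\le\nu^{-C}z$. Consider the maximal interval on which $\norm{h_{\neq}}_{L^2_q}\le z^{1/2}$. On it, \eqref{H2} gives $\norm{h_{\neq}}_{L^2_q}\le z^{1/4}e^{-\delta\Theta/2}$. By \eqref{Xint} and \eqref{W},
\[
\zeta\le\nu^{-C}z^{1/8}\le\nu .
\]
Proposition \ref{prop:late} then gives $\norm{h_{\neq}}_{L^2_q}\le\nu^{-C}z<z^{1/2}$. So the interval is $[0,\infty)$, and
\[
\norm{\bm-\bm^{lin}}_\psi\le\nu^{-C}z^{9/8}.
\]
By \eqref{ker}, the term $\mu-\mu'$ changes the kernel by $O(z^2)$ in operator norm. Hence $\norm{\bm^{lin}-z\bm^\phi}_\psi\le\nu^{-C}z^3$. We conclude that
\[
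|\hat\rho(t,k)-z\hat\rho^\phi(t,k)|\le\nu^{-C}z^{9/8}e^{-(1-\theta)\Phi(t)}\le\nu^{-C}ze^{-\Phi(t)-2Y}.
\]
This is at most half of $z|\hat\rho^\phi(t,k)|$, and the claim follows.
\end{proof}

\subsection{The Landau mode}

Take $G_{in}=\mu$. Choose $k$ and $\lambda_0$ with $D_k(\lambda_0)=0$ and $\operatorname{Re}\lambda_0=-\gamma_L$. Let $\tilde\K(\lambda)$ be the Laplace transform of $\K_k[\mu]$. By Lemma \ref{lem:lin}(a), $\det(1-\tilde\K(\lambda))$ converges to $D_k(\lambda)$ locally uniformly. By Hurwitz's theorem, there are $\lambda=\lambda_0+o(1)$ and a unit vector $\mathbf z$ with $\tilde\K(\lambda)\mathbf z=\mathbf z$. By \eqref{ker}, all components of $\mathbf z$ except the first are $o(1)$.

Let
\[
f=\nabla_v\cdot\big(-E\mu+\nu(M\nabla_v\mu+\rho v\mu-J\mu)\big)
\]
be built from the moment vector $\mathbf z$, and set $\phi_\lambda=\int_0^\infty e^{-\lambda s}e^{s\cA}f\dd s$. By Lemma \ref{lem:semi},
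\[
\norm{e^{s\cA}f}_{H^N_m}\lesssim\jap s^Ne^{C\nu s-c\nu sa(s)^2},\qquad\text{so}\qquad
\norm{\phi_\lambda}_{H^N_m}\le e^{C\nu^{-1/2}}.
\]
We have $(\lambda-\cA)\phi_\lambda=f$ and $\bm_k[\phi_\lambda]=\mathbf z$. Thus $e^{\lambda t}\phi_\lambda$ solves the linearized equation. Taking $\phi$ proportional to $\operatorname{Re}\phi_\lambda$, we get
\begin{equation}\label{Lmode}
|\hat\rho^\phi(t,k)|\ge\exp\big(-(\gamma_L+o(1))t-C\nu^{-1/2}\big)\qquad(t\ge0).
\end{equation}

\subsection{A narrow dip in the Maxwellian}\label{sec:dip}

\begin{proposition}\label{prop:dip}
Let $\nu t_f^3\ge C_1\Lambda$ and $\nu\Lambda t_f\le c_1$, with $C_1$ large and $c_1$ small. Then there are $G_{in}$ and $\phi$ such that
\[
|\hat\rho^\phi(t_f,e_1)|\ge\exp\big(-(1+10\theta)\Phi(t_f)-C\Lambda\big).
\]
\end{proposition}

\begin{proof}
Put
\[
\ell=\ell(t_f),\qquad R=\sqrt{\frac\ell{\nu t_f}},\qquad H=\frac{80}\theta,\qquad \Gamma_0=\frac{8H\ell}R .
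\]
By the choice of $C_1$ and $c_1$, the quantities $R/t_f$ and $\Gamma_0$ are as small as we wish in terms of $\theta$. Note that $\nu R^3=\ell R/t_f$ and $R\le T$. All times below are at most $t_f\le1/\nu$.

\emph{Step 1: the data.} Define Gaussians $\varphi_\sigma$ by
\[
\hat\varphi_\sigma(\eta)=\exp\big(-\sigma\eta_1^2-\tfrac12(\eta_2^2+\dots+\eta_n^2)\big),
\]
so that $\varphi_{1/2}=\mu$. Let $\sigma_0=\theta\nu t_f$ and
\[
G_{in}=\mu+\varsigma\big(2\varphi_{1/4+\sigma_0/2}-\mu-\varphi_{\sigma_0}\big),\qquad \varsigma=c\,\eps\,\sigma_0^{(2N+1)/4}.
\]
The bracket has zero mass, momentum and energy, and its $H^N_m$ norm is $O(\sigma_0^{-(2N+1)/4})$. So $G_{in}$ is admissible of size $\eps/2$ when $c$ is small. By the definition of $\ell$,
\begin{equation}\label{size}
\varsigma R^2\approx\ell e^{-\ell}.
\end{equation}
We have $e^{\nu\tau L}\varphi_{\sigma_0}=\varphi_{\sigma(\tau)}$, where $\sigma(\tau)=\sigma_0e^{-2\nu\tau}+b(\tau)$. In particular,
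\[
\theta\nu t_f\le\sigma(\tau)\le\nu(\tau+\theta t_f).
\]
Take $\phi=2\cos x_1\,(2\varphi_{\sigma_0}-\mu)$. We normalize $\phi$ only at the end, at the cost of a factor $\nu^C$.

Write $\bm(t)=\bm^\phi_{e_1}(t)$, $\hat\rho(t)=\hat\rho^\phi(t,e_1)$, $S=S_{e_1}$ and $\K=\K_{e_1}[\mu]$. The linear problem is invariant under $(x,v)\mapsto(-x,-v)$, so $\hat\rho$ is real. Define
\begin{gather*}
P(t,\tau)=\varsigma\,a(s)S(s)e^{-\sigma(\tau)a(s)^2},\qquad V(t)=2S(t)e^{-\sigma_0a(t)^2},\\
U(t)=V(t)+\int_0^tP(t,\tau)\hat\rho(\tau)\dd\tau .
\end{gather*}
The dip $-\varsigma\varphi_{\sigma_0}$ produces the \emph{positive} kernel $P$. By \eqref{mom} and \eqref{ker},
\begin{equation}\label{meq}
\bm=\K*\bm+\big(U-e^{-t^2/2}\big)\be+\mathbf r,\qquad
|\mathbf r(t)|\le r_0(t)+\int_0^tr_1(t,\tau)|\bm(\tau)|\dd\tau,
\end{equation}
where
\begin{align*}
r_0&=o(1)\big(V+e^{-t}\big)+C\,\mathbf 1_{t\ge HR}\jap t^5e^{-\sigma_0a(t)^2},\\
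r_1&=o(1)\big(P+e^{-s}\big)+C\,\mathbf 1_{s\ge HR}\jap s^5e^{-\sigma_0a(s)^2}.
\end{align*}
To see this, note that the two wide Gaussians give the terms $e^{-t}$ and $e^{-s}$. For the narrow Gaussian and $1\le s\le HR$, the error in \eqref{ker} is at most
\[
C\nu^{1/2}R\,\Lambda^{3/2}S(s)^{-1/2}P .
\]
This is $o(1)P$, since $S(s)^{-1/2}\le e^{\nu H^3R^3}\le\nu^{-1/20}$. The range $s\le1$ is absorbed in $o(1)e^{-s}$, and the error in \eqref{mom} is treated in the same way.

\emph{Step 2: a continuity argument.} We claim that on $[0,t_f]$
\begin{equation}\label{cone}
U>0,\qquad |U'|\le\Gamma_0U,\qquad \big|\bm-\tfrac12U\be\big|\le\tfrac14U .
\end{equation}
At $t=0$ we have $U=2$, $U'=0$ and $\bm=\be+o(1)$, so \eqref{cone} holds strictly. Assume that it holds on $[0,t]$. Then $\hat\rho\ge U/4$ and $|\bm|\le U$ there. In particular,
\[
V\le U,\qquad \int_0^tP|\bm|\dd\tau\le4U(t),\qquad U(t-s)\le e^{\Gamma_0s}U(t).
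\]

We first improve the last bound for long delays. Let $R/2\le s\le\min(t,R/\sqrt\theta)$. In the integral that defines $U(t)$, keep only the delays in $[s-1/\Gamma_0,s]$. This gives
\[
U(t)\gtrsim\Gamma_0^{-1}\varsigma R\,e^{-\nu(t+\theta t_f)s^2-\nu s^3}U(t-s).
\]
By \eqref{size}, $\Gamma_0^{-1}\varsigma R\approx e^{-\ell}$. Also $\nu s^3\le\theta\ell/2$. Hence
\begin{equation}\label{step}
U(t)\ge\exp\big(-(1+\theta)\ell-\nu(t+\theta t_f)s^2\big)U(t-s).
\end{equation}
The same holds at all earlier times. For $R\le s\le2R$, the exponent is at least $-10\ell$. Any $s\ge R$ is a sum of at most $s/R$ such delays, so
\[
U(t-s)\le e^{10\ell s/R}U(t)\qquad(R\le s\le t).
\]
For $s=yR\ge HR$, it follows that
\begin{equation}\label{tail}
e^{-\sigma_0a(s)^2}U(t-s)\le e^{\ell(10y-\theta y^2/4)}U(t)\le e^{-10H\ell}U(t)\le\nu^{100}U(t).
\end{equation}
So the delays $s\ge HR$ are negligible. Taking $s=t$ and using $U(0)=2$ gives the same conclusion for the source terms. In particular $|\mathbf r|=o(1)U$.

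Next we estimate $U'$. Since $P(t,t)=0$, we only need
\begin{align*}
\partial_tP&=\Big(\frac{e^{-\nu s}}{a(s)}-\nu a(s)^2-2\sigma(\tau)a(s)e^{-\nu s}\Big)P,\\
V'&=-\big(\nu a(t)^2+2\sigma_0a(t)e^{-\nu t}\big)V .
\end{align*}
For $s\le HR$ we have $\nu a^2+2\sigma a\le5H\ell/R$. For $s\ge R/\ell$ we have $1/a\le2\ell/R$. On $s\le R/\ell$, the term $P/a$ contributes at most
\[
\varsigma\,\frac R\ell\,e^{8H}U(t)\lesssim\frac{e^{-\ell}}RU(t),
\]
by \eqref{size}. Together with \eqref{tail}, these bounds give
\[
|U'|\le(5H+3)\frac\ell RU\le\frac34\Gamma_0U .
\]
This improves the second condition in \eqref{cone} and keeps $U$ positive.

Finally, let $\mathbf d=\bm-\frac12U\be$. We have $|U(t-s)-U(t)|\le\Gamma_0se^{\Gamma_0s}U(t)$. By Lemma \ref{lem:lin}(a),
\[
\K*(U\be)=-\big(1-e^{-t^2/2}\big)U\be+O\big(\Gamma_0+o(1)\big)U .
\]
So \eqref{meq} becomes
\[
\mathbf d-\K*\mathbf d=e^{-t^2/2}\big(\tfrac12U-1\big)\be+O\big(\Gamma_0+o(1)\big)U .
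\]
Since $U(0)=2$, the first term on the right is also $O(\Gamma_0)U$. We may assume $\Gamma_0\le\gamma_L/2$. Then Lemma \ref{lem:lin}(b) gives $|\mathbf d|\le C(\Gamma_0+o(1))U\le U/8$. This proves \eqref{cone}.

\emph{Step 3: iteration.} Starting from $t_f$, apply \eqref{step} repeatedly with
\[
s=s(t)=\sqrt{\frac\ell{\nu(t+\theta t_f)}}\in\Big[\frac R2,\frac R{\sqrt\theta}\Big].
\]
Each step costs a factor $e^{-(2+\theta)\ell}$. Since $s(t)\le\theta^2t_f$, the integral of $1/s(\cdot)$ over each step is at least $1-\theta$. So the number of steps is at most
\[
\frac1{1-\theta}\int_0^{t_f}\frac{\mathrm dt}{s(t)}\le\frac{(1+\theta)^{3/2}}{1-\theta}\cdot\frac23\sqrt{\frac{\nu t_f^3}\ell}.
\]
The leftover interval has length at most $R/\sqrt\theta$. By \eqref{cone}, it costs at most $e^{-C\ell}$. Hence
\[
\hat\rho(t_f)\ge\tfrac14U(t_f)\ge\exp\Big(-(1+10\theta)\tfrac43\sqrt{\nu t_f^3\ell}-C\Lambda\Big).
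\]
For $t\le t_f$ we have $\ell(t)\ge\ell$ and $2\sqrt{\nu t\ell(t)}\le\gamma_L$. Therefore $\Phi(t_f)\ge\frac43\sqrt{\nu t_f^3\ell}$, and the proposition follows.
\end{proof}

In this construction, the datum given by Lemma \ref{lem:transfer} is a finite combination of Gaussians with trigonometric coefficients. It is at least $\mu/2$, because $\varphi_{\sigma_0}\le\sigma_0^{-1/2}\mu$.

\subsection{End of the proof of Theorem \ref{thm2}}

Recall that $\norm E_2\lesssim\norm{F_{\neq}}_{L^2_q}$. Let $\nu t^3\ge C_1\Lambda$. If $C_1$ is large, then $\theta\Phi(t)$ exceeds any given multiple of $\Lambda$.

If $\nu\Lambda t\le c_1$, apply Proposition \ref{prop:dip} and Lemma \ref{lem:transfer} with $Y=11\theta\Phi(t)$. If $\nu\Lambda t\ge C_1$, then
\[
0\le\gamma_Lt-\Phi(t)\lesssim(\nu\Lambda)^{-1},
\]
and this is at most $\theta\Phi(t)$ when $C_1$ is large. In that case apply \eqref{Lmode} and Lemma \ref{lem:transfer} with $Y=2\theta\Phi(t)$. This proves (iii).

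For (iv), fix $\theta$. When $\nu t^3\le C_1\Lambda$, use \eqref{early}. When $c_1\le\nu\Lambda t\le C_1$, we have $\Theta(t)\approx t$, and we use \eqref{Lmode} and Lemma \ref{lem:transfer} with $Y=Ct$. At all other times, use (iii) and $\Phi\approx\Theta$. \qed

\medskip
To deduce \eqref{law}, note that $\ell(s)=\ell(t)+O(\log(t/s))$ for $s\le t$. Hence $\Phi(t)\sim\frac43\sqrt{\nu t^3\ell(t)}$ in the middle range, and $\Phi(t)\sim\gamma_Lt$ in the last range. In both ranges $\log(1/\eps)=o(\Phi(t))$.

\end{document}
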